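\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\phi{\varphi}
\def\eps{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title[Connected sums and Lagrangian embeddings]%
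{Necks, connected sums, and the topology of\\
Hamiltonian-minimal Lagrangian embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, after adding handles, Hamiltonian minimality puts no
restriction on the topology of a closed Lagrangian submanifold in
$\C^m$, $m\ge3$. Let $\cK^m$ be the $m$-dimensional Klein bottle.
Every Lagrangian immersion of a closed manifold $M$ is approximated by
Hamiltonian-minimal Lagrangian embeddings of connected sums
$M\cs k\cK^m$. For every $M$ and all large $k$, the manifold
$M\cs k\cK^m$ has a Hamiltonian-minimal Lagrangian embedding if and
only if it has a Lagrangian embedding. In particular, every closed
orientable $3$-manifold is a connected summand of a
Hamiltonian-minimal Lagrangian submanifold in~$\C^3$.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the question of which closed manifolds occur as
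Hamiltonian-minimal Lagrangian submanifolds in $\C^m$. For $m\ge3$ we
answer it up to connected sums with Klein bottles.

Following Oh~\cite{Oh}, one says that a Lagrangian immersion is
\emph{Hamiltonian-minimal} (\emph{$H$-minimal}, or Hamiltonian
stationary) if no Hamiltonian variation changes its volume to first
order. Products of circles have this property. Further tori in $\C^2$
were found in~\cite{CU} and~\cite{HR}, and examples in higher
dimensions in~\cite{Do} and~\cite{AC}. Mironov~\cite{Mi} associated an
$H$-minimal immersion with an intersection of real quadrics. Mironov
and Panov~\cite{MP} proved that it is an embedding exactly when the
corresponding polyhedron is Delzant, and thereby obtained embedded
examples with rich topology. These manifolds are still very special:
each carries a free torus action and fibres over a torus.
Butscher~\cite{Bu2} obtained examples for the related Legendrian
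problem in spheres by a gluing construction with finite symmetry.

Without the condition of $H$-minimality there is much more freedom. By
the Gromov--Lees theorem~\cite{Le}, a closed $m$-manifold $M$ has a
Lagrangian immersion in $\C^m$ if and only if $TM\otimes\C$ is
trivial. Polterovich's surgery~\cite{Po} trades each double point for
a summand $S^{m-1}\times S^1$ or $\cK^m$, where the \emph{Klein
bottle} $\cK^m$ is the nonorientable $S^{m-1}$-bundle over the circle.
Thus $M$ becomes a Lagrangian submanifold after adding handles.
$H$-minimality, on the other hand, is a determined elliptic equation
of fourth order, and its closed solutions come in finite-dimensional
families.

We prove that all this freedom is nevertheless available. Let $m\ge3$
and let $\iota\colon M\looparrowright\C^m$ be any Lagrangian immersion
of a closed connected manifold. Then \emph{every neighbourhood of
$\iota(M)$ contains an embedded $H$-minimal Lagrangian submanifold
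diffeomorphic to $M\cs k\cK^m$, for all large $k$ having the parity of
the number of double points of $\iota$} (Theorem~\ref{main}). Outside
a set of small volume in $M$, the embedding is $C^1$-close to $\iota$.
It follows that \emph{for every closed connected $M$ and all large
$k$, the manifold $M\cs k\cK^m$ has an $H$-minimal Lagrangian
embedding in $\C^m$ if and only if it has a Lagrangian embedding}
(Theorem~\ref{stable}). Every closed orientable $3$-manifold is a
connected summand of an $H$-minimal submanifold in $\C^3$, and every
finitely presented group is a free factor of the fundamental group of
one in $\C^4$ (Examples~\ref{dim3} and~\ref{groups}). The statement is
similar in form to Taubes's theorem~\cite{Ta} on anti-self-dual
metrics on connected sums.

The proof has a mechanical description. The failure of $\iota$ to be
$H$-minimal is a distribution of forces on $M$. We construct
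$H$-minimal necks which join two transverse sheets and transmit a
force between them (Section~\ref{necks}). From copies of the simplest
manifold of~\cite{Mi} and~\cite{MP} we build rigid frameworks
(Section~\ref{frames}). Many such frameworks, attached to $M$ at a
dense set of points, absorb all the forces (Section~\ref{gluing}). The
resulting immersion is then put in general position and its double
points are resolved, without losing $H$-minimality
(Section~\ref{embed}).

Our necks extend those of Lawlor~\cite{La}, and use the ansatz of
evolving quadrics from~\cite{Jo} and~\cite{JLT}. The $SO(m)$-invariant
solutions of the equation were studied in~\cite{ACR} and~\cite{Do}.
Gluing of Lawlor necks is well developed for special Lagrangian
submanifolds, see e.g.~\cite{Bu1} and~\cite{Pa}; there the pieces to
be glued already solve the equation. The scaling at which many small
necks produce a force of order one is that of Cioranescu and
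Murat~\cite{CM}, and the language of motions and loads is taken from
rigidity theory.

We give no bound on the number of handles. Our embedded manifolds are
nonorientable, which for even $m$ and large $k$ is forced by the Euler
characteristic. In particular, we do not decide the question raised
in~\cite{MP} of whether $S^{m-1}\times S^1$ itself has an $H$-minimal
embedding for odd~$m$.

\medskip

The following conventions are used below:
\begin{itemize}
\item $m\ge3$, an exponent $p>m$ is fixed, and $p'=p/(p-1)$;

\item $\cH$ is the space of real functions on $\C^m$ which are sums of
a Hermitian form, a linear function and a constant; these are the
Hamiltonians of rigid motions, and $D=\dim\cH=(m+1)^2$;

\item $\cH|_M$ is the space of pullbacks of these functions to an
immersed manifold $M$, and a finite set $T\subset M$ is
\emph{determining} if the evaluation map $\cH|_M\to\R^T$ is an
isomorphism;

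\item $\chi$ is a smooth function on $\R^m$, supported in $|x|<1$ and
equal to $1$ for $|x|\le1/2$;

\item $C$ and $c$ denote positive constants which may change from line
to line.
\end{itemize}

\section{Forces and bodies}\label{forces}
Let $X\colon M\looparrowright\C^m$ be a Lagrangian immersion of class
$W^{2,p}$. Its Lagrangian angle $\theta$ is defined locally by
$X^*(dz_1\wedge\dots\wedge dz_m)=e^{i\theta}d\mathrm{vol}$, and
$d\theta$ is defined globally. The \emph{force} of $X$ is the
distribution $\Phi(X)=\Delta\theta\,d\mathrm{vol}$, that is,
\[
  \langle\Phi(X),f\rangle=-\int_M\langle d\theta,df\rangle\,d\mathrm{vol}.
\]
Up to sign, this is the first variation of volume along $i\nabla f$.
So $X$ is $H$-minimal if and only if $\Phi(X)=0$, see~\cite{Oh}. In
this case the sheets of $X$ are real analytic~\cite{CW}. Rigid motions
preserve volume, and hence for closed $M$ we have
\begin{equation}\label{noether}
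  \langle\Phi(X),h\circ X\rangle=0\quad\text{for all }h\in\cH.
\end{equation}

For the graph $x+i\nabla f(x)$ over a domain in $\R^m$, the force is
\begin{equation}\label{graph}
  \Phi(f)=\dv\bigl(\Theta(\nabla^2f)\nabla^3f\bigr),
\end{equation}
where $\Theta$ is a smooth tensor-valued function and
$\dv(\Theta(0)\nabla^3f)=\Delta^2f$. More generally, let $\iota$ be a
smooth Lagrangian immersion of a closed manifold. Fix a Weinstein
neighbourhood, let $\iota_u$ be the immersion given by the graph of
$du$, and identify functions with densities by the volume of $\iota$.
For $u\in W^{3,p}$ with small $C^2$-norm we have
\begin{equation}\label{expand}
  \Phi(\iota_u)=\rho+\cJ u+\dv\bigl(a(u)\cD u\bigr),\qquad
  \cD u=(\nabla u,\nabla^2u,\nabla^3u).
\end{equation}
Here $\rho=\Phi(\iota)$, the operator $\cJ$ has principal part
$\Delta^2$, and $a(u)$ is a smooth function of $(x,\nabla u,\nabla^2u)$
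with $|a(u)|\le C\|u\|_{C^2}$. By~\eqref{noether}, $\rho$ is
orthogonal to $\cH|_M$. If $\rho=0$, then the image of $\cJ$ is also
orthogonal to $\cH|_M$, and by~\cite{Oh} $\cJ$ is the self-adjoint
operator of the quadratic form
\begin{equation}\label{second}
  \int_M\bigl((\Delta u)^2-2\langle\mathrm{II}(\nabla u,\nabla u),
  i\nabla\theta\rangle+\langle du,d\theta\rangle^2\bigr)\,d\mathrm{vol},
\end{equation}
where $\mathrm{II}$ is the second fundamental form.

The manifold corresponding to one quadric in~\cite{MP} is
\[
  N=\{e^{it}x\colon x\in S^{m-1}\subset\R^m,\ t\in\R\}.
\]
It is embedded and $H$-minimal. It is diffeomorphic to
$S^{m-1}\times S^1$ for even $m$, and to $\cK^m$ for odd $m$. A
\emph{body} is the image of $N$ under a map $z\mapsto sUz+z_0$ with
$s>0$ and $U\in U(m)$. The first statement below is known,
see~\cite{JLS}.

\begin{lemma}\label{body}\

{\rm(1)} The kernel of $\cJ$ on a body $B$ is $\cH|_B$.

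{\rm(2)} Every Lagrangian disc meets some arbitrarily small body
transversally in exactly two points.
\end{lemma}
\begin{proof}
The metric on $N$ is $dt^2+g_{S^{m-1}}$, we have
$\nabla\theta=m\partial_t$, and
$\langle\mathrm{II}(v,v),i\partial_t\rangle=|v|^2$. Let $Y_l$ be a
spherical harmonic of degree $l$. By~\eqref{second}, $\cJ$ multiplies
$e^{ikt}Y_l$ by
\[
  \bigl(k^2+l(l+m-2)-m\bigr)^2+m^2(k^2-1).
\]
This vanishes only for $(k,l)=(0,0),(0,2),(\pm1,1)$, which proves~(1).
For $0<|b|<1$, the plane $\R^m+ib$ meets $N$ transversally in the two
points $\pm\sqrt{1-|b|^2}\,b/|b|+ib$. Now~(2) follows by rescaling.
\end{proof}

A point $x\in M$ is \emph{simple} for an immersion $\iota$ if no other
point has the same image. We write $\Sigma$ for the set of points
which are not simple, and put
\[
  \mathcal W=\{(x,y)\in M\times M\colon x\ne y,\ \iota(x)=\iota(y)\}.
\]

\begin{lemma}\label{simple}
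If $M$ is closed and connected, and $\iota$ is $H$-minimal and has a
simple point, then $\Sigma$ is a compact subanalytic set of dimension
less than~$m$.
\end{lemma}
\begin{proof}
The set $\mathcal W$ is compact and analytic. Consider those $x$ for
which the sheet at some $y\ne x$ has the same germ as the sheet
at~$x$. They form an open set. It is also closed, by compactness of
$\mathcal W$ and analytic continuation. It misses the simple point, so
it is empty. Hence $\dim\mathcal W<m$.
\end{proof}

\section{Necks}\label{necks}
An ordered pair $\Pi=(\Pi^-,\Pi^+)$ of transverse Lagrangian planes is
unitarily equivalent to
$(\R^m,\mathrm{diag}(e^{i\phi_1},\dots,e^{i\phi_m})\R^m)$, with angles
$\phi_j\in(0,\pi)$ which are unique up to order. Interchanging the
planes replaces $\phi_j$ by $\pi-\phi_j$. Lawlor's necks exist when
$\sum\phi_j=\pi$. We remove this restriction by allowing the
Lagrangian angle to vary.

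\begin{construction}[$H$-minimal neck]\label{neck}
Take $\alpha_1,\dots,\alpha_m>0$ and $b\ge0$. Put
\[
  P_0(y)=\prod_{j=1}^m(1+\alpha_jy^2),\qquad
  P_1(y)=\frac{P_0(y)-(1+by^2)^2}{y^2}.
\]
The polynomial $P_1$ has degree $2m-2$, and we assume that it is
positive on $\R$. Define
\[
  \psi_j(y)=\int_0^y\frac{\alpha_j(1+bs^2)\,ds}
  {(1+\alpha_js^2)\sqrt{P_1(s)}},\qquad
  w_j(y)=\sqrt{\alpha_j^{-1}+y^2}\;e^{i\psi_j(y)}.
\]
The \emph{neck} $\cN$ is given by
\[
  X\colon S^{m-1}\times\R\to\C^m,\qquad
  X(x,y)=(x_1w_1(y),\dots,x_mw_m(y)).
\]

The function $\zeta=\overline w_jw_j'=y+i(1+by^2)/\sqrt{P_1}$ does not
depend on $j$. It follows that $X$ is Lagrangian, that $\partial_yX$
is orthogonal to the slices $y=\mathrm{const}$, and that
$\theta=\sum\psi_j+\arg\zeta$. We have $|\zeta|^2=P_0/P_1$, so
$\sin\arg\zeta=(1+by^2)/\sqrt{P_0}$. Logarithmic differentiation of
this identity gives $\theta'=2b/\sqrt{P_1}$. Put
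$s^2=\sum x_j^2|w_j|^{-2}$. Then $|\partial_yX|=|\zeta|s$, and the
volume element of a slice is $|w_1\cdots w_m|s\,dx$. So the flux
density of $\nabla\theta$ through a slice is
$2b(\alpha_1\cdots\alpha_m)^{-1/2}dx$. It does not depend on $y$, and
therefore $\cN$ is $H$-minimal. The total \emph{flux} is positive when
$b>0$, and rescaling by $\eps$ multiplies it by $\eps^{m-2}$.

Put $\phi_j=2\psi_j(+\infty)$. As $\arg\zeta$ goes from $\pi$ to $0$,
we have
\begin{equation}\label{sum}
  \phi_1+\dots+\phi_m=\pi+2b\int_\R\frac{dy}{\sqrt{P_1(y)}}.
\end{equation}
Suppose that all $\phi_j<\pi$. Then $\cN$ is embedded, because the
$\psi_j$ are increasing. Since $\psi_j'=O(|y|^{1-m})$, its two ends
are graphs of gradients $\nabla f_0^\pm$ over a pair of planes with
angles $\phi_j$, and $\nabla^kf_0^\pm=O(r^{4-m-k})$ for $k\ge1$. Here
$r$ is the distance to the origin.
\end{construction}

Let $W^{3,p}_\beta$ be the space of functions on $\cN$ with
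$r^{k-\beta}\nabla^kv\in L^p(r^{-m}d\mathrm{vol})$ for $k\le3$. Let
$W^{-1,p}_{\beta}$ be the space of distributions $G_0+\dv Y$ with
$r^{-\beta}G_0$ and $r^{-\beta-1}Y$ in the same $L^p$ space. On the
ends $\cJ$ is asymptotic to the Euclidean $\Delta^2$, whose indicial
roots are integers. By~\cite{LM}, the operator
\[
  \cJ\colon W^{3,p}_{3/2}\to W^{-1,p}_{-5/2}
\]
is Fredholm, and its cokernel is dual to the kernel of $\cJ$ at the
weight $5/2-m$. We call $\cN$ \emph{nondegenerate} if this operator is
surjective.

\begin{proposition}\label{angles}
Every point of $Q=\{\phi\in(0,\pi)^m\colon\sum\phi_j\ge\pi\}$ is the
angle vector of a neck. The angle vectors of degenerate necks form a
closed nowhere dense subanalytic subset $Z\subset Q$.
\end{proposition}
\begin{proof}
The parameters $(\alpha,b)$, taken up to a common positive factor,
form a connected $m$-manifold with boundary $\{b=0\}$. We first show
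that the map $\phi$ is proper over $Q$. Normalise so that
$1=\alpha_1\ge\dots\ge\alpha_m$. The substitution $v=y^2$ gives
\[
  \phi_j=\int_0^\infty\frac{\alpha_j\tan\gamma(v)}{1+\alpha_jv}\,dv,
  \qquad\sin\gamma(v)=\frac{1+bv}{\prod_k(1+\alpha_kv)^{1/2}}.
\]
Take a sequence of parameters for which $\phi$ stays in a compact
subset of $Q$, and suppose that $\alpha_m\to0$.

If $\alpha_2\to0$ along a subsequence, then Fatou's lemma gives
$\liminf\phi_1\ge\int_0^\infty v^{-1/2}(1+v)^{-1}dv=\pi$, which is
impossible. So $\alpha_2\ge c$. Since $m\ge3$, this implies
\[
  \sin\gamma(v')\le C\Bigl(\frac{1+\alpha_mv}{1+\alpha_mv'}\Bigr)^{1/2}
  \sin\gamma(v)\quad\text{for }1\le v\le v'.
\]
Put $V=\alpha_m^{-1/2}$. Integrating over $[1,V]$, we get
$\pi>\phi_1\ge c\sin\gamma(V)\log V$, so $\sin\gamma(V)\to0$. The part
of the integral for $\phi_m$ over $v\ge V$ is then at most
$C\sin\gamma(V)$. The part over $v\le V$ is at most
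$\alpha_m(1+V)\phi_1$. Hence $\phi_m\to0$, a contradiction.

Thus $\alpha_m\ge c$, and $b$ is bounded because $P_1(0)>0$. If a
limit of the polynomials $P_1$ had a real root, this root would be
multiple, and Fatou's lemma would give $\phi_j\to\infty$. This proves
properness.

By~\eqref{sum}, the preimage of $\partial Q$ is $\{b=0\}$. These are
Lawlor's necks, and $\phi$ maps $\{b=0\}$ bijectively onto
$\partial Q$, see~\cite{La} and~\cite{JLT}. So $\phi$ has degree $1$
modulo $2$ over $Q$, and it is onto.

In the coordinates $(x,y)$, the metric and the form
$\langle\mathrm{II}(\cdot,\cdot),i\,\cdot\rangle$ are algebraic in
$(x,y,\alpha,b)$. Their expansions at infinity are locally uniform for
complex values of the parameters. By~\eqref{second}, the operators
$\cJ$ form an analytic Fredholm family, so degeneracy is an analytic
condition. For $b=0$ we have $\cJ=\Delta^2$. An element $v$ of the
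kernel at the negative weight $5/2-m$ decays with its derivatives, and
the maximum principle gives $\Delta v=0$ and then $v=0$. So the
degenerate parameters form a proper analytic subset. By properness,
its image in $Q$ is closed and subanalytic of dimension less than~$m$.
\end{proof}

An ordered pair of transverse planes is \emph{good} if
$\sum\phi_j>\pi$ and $\phi\notin Z$. A transverse intersection point
of two Lagrangian sheets is \emph{resolvable} if the tangent planes
form a good pair in at least one order, and \emph{admissible} if they
do so in both orders. These conditions are open. The two orders have
angle sums adding up to $m\pi>2\pi$. Hence admissible intersections
exist, and the nonresolvable pairs lie locally in a closed nowhere
dense subanalytic set.

We next express the presence of a small neck as a force acting on two
sheets.

\begin{construction}[force of a neck]\label{nforce}
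Fix a good pair $\Pi_0$ and a neck $\cN$ asymptotic to it, with flux
$q_0>0$. By properness, all constants below are uniform when $\Pi_0$
ranges over a compact set of good pairs.

For $\Pi$ near $\Pi_0$, choose unitary maps
$U^\pm\colon\R^m\to\Pi^\pm$ depending smoothly on $\Pi$. Choose also a
smooth family of symplectic embeddings of $\{|\xi|<cr\}\subset T^*\cN$
in $\C^m$, which is a Weinstein neighbourhood for $\Pi=\Pi_0$, and is
given on the ends by
$(x,\xi)\mapsto U^\pm(x+i\nabla f_0^\pm+i\xi)$. Such a family is
obtained by cutting off the Hamiltonians of the rotations of the two
ends. The force of the graph of $dv$ is a smooth function of $\Pi$ and
$v\in W^{3,p}_{3/2}$ with values in $W^{-1,p}_{-5/2}$. By
nondegeneracy and the implicit function theorem, there are embedded
Lagrangians $\cN(\Pi,G)$ with force $G$, depending smoothly on $\Pi$
and on small $G$, such that $\cN(\Pi_0,0)=\cN$. Their ends are graphs
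of $\nabla f^\pm$ over $\Pi^\pm$, with $f^\pm$ bounded in
$W^{3,p}_{3/2}$.

Let $R$ be large, and suppose that $G=(G^-,G^+)$ is supported on the
ends, in $|x|\ge2R$. Fill in each end by setting
$f_R^\pm=(1-\chi(x/R))f^\pm$ on $\Pi^\pm$. Then
\begin{equation}\label{fill}
  \Phi(f_R^\pm)=F^\pm(\Pi,G)+G^\pm,
\end{equation}
where $F^\pm(\Pi,G)$ is a smooth function supported in $|x|\le R$.

Now take a small $\delta>0$, a number $R'\gg R$, and $q>0$. Define
$\eps$ and $\lambda$ by
\[
  q=\eps^{m-2}q_0,\qquad\lambda=R\eps.
\]
Let $S^\pm$ be Lagrangian sheets of class $W^{2,p}$ meeting at $z$,
whose tangent planes within distance $4R'\eps$ of $z$ are
$C\delta$-close to $\Pi_0^\pm$. Fix unit vectors
$e^\pm\in\Pi_0^\pm$. Let $\Pi^\pm$ be the tangent plane of
$\eps^{-1}(S^\pm-z)$ at the point lying over $R'e^\pm$. Write
$\eps^{-1}(S^\pm-z)$ as the graph of $\nabla s^\pm$ over the ball
$|x|\le3R'$ in $\Pi^\pm$, and let $\ell^\pm$ be the affine Taylor
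polynomial of $s^\pm$ at that point. Put
\[
  \tilde s^\pm=\ell^\pm+\chi(x/2R')(s^\pm-\ell^\pm),\qquad
  G^\pm=(1-\chi(x/4R))\,\Phi(\tilde s^\pm).
\]
Let $\widehat G$ be the radial retraction of $G$ onto the ball of
radius $\delta$ in $W^{-1,p}_{-5/2}$. The \emph{neck force} $F^\pm$ is
the density $\eps^{-2}F^\pm(\Pi,\widehat G)(x/\eps)\,dx$, carried to
$S^\pm$ by orthogonal projection. It depends continuously on $S^\pm$
and~$q$.
\end{construction}

\begin{lemma}\label{insert}
Let $\delta$ be small and $R$ large.

{\rm(1)} The force $F^\pm$ is supported within distance $2\lambda$ of
$z$, and
\[
  |F^\pm|\le CR^{-1/2}\lambda^{-2},\qquad
  \Bigl|\int F^\pm\mp q\Bigr|\le C\delta q,
\]
with $C$ independent of $\delta$, $R$, $R'$ and $q$.

{\rm(2)} Suppose that $\Phi(S^\pm)=F^\pm+E^\pm$ within distance
$4R'\eps$ of $z$, where $|E^\pm|\le C$ and $E^\pm=0$ within distance
$6\lambda$ of $z$. Suppose also that
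\begin{equation}\label{curv}
  (R'\eps)^{1-m/p}\|\mathrm{II}\|_{L^p}\le C(R/R')^{3/4}
\end{equation}
on the part of $S^\pm$ at distance between $R'\eps/4$ and $4R'\eps$
from $z$. Let $R'$ be large in terms of $\delta,R$, and $\eps$ small in
terms of $\delta,R,R'$. Then two discs of radius about $\lambda$ in
$S^\pm$ can be replaced by a piece of $z+\eps\cN(\Pi,G)$, so that the
result is an embedded Lagrangian with force~$E^\pm$.
\end{lemma}
\begin{proof}
We omit the signs. On $R/4\le|x|\le2R$, the function $f$ solves
$\Phi(f)=0$, and $|\nabla^kf|\le CR^{3/2-k}$ for $k\le2$. Interior
estimates for~\eqref{graph} give the same bounds for higher $k$ on
$R/2\le|x|\le R$. Hence $|F(\Pi,\widehat G)|\le CR^{-5/2}$. By the
divergence theorem, the integral of $F^\pm(\Pi,\widehat G)$ is $\pm$
the flux through the middle of $\cN(\Pi,\widehat G)$, which is
$q_0+O(\delta)$. This proves~(1).

Under the assumptions of (2) we have
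$\Phi(\tilde s)=F(\Pi,\widehat G)+G$. For $|x|<R'$, the distribution
$G$ is the rescaled force $E$, of size $O(\eps^2)$. The function
$s-\ell$ vanishes with its first two derivatives at a point of the
annulus $R'/2\le|x|\le3R'$. By Morrey's inequality, its $W^{3,p}$-norm
there is controlled by~\eqref{curv}. Using~\eqref{graph}, we obtain
\[
  \|G\|_{W^{-1,p}_{-5/2}}\le C(R')^{1/2}(R/R')^{3/4}+C(R')\eps^2<\delta.
\]
So $\widehat G=G$, and $\Phi(\tilde s)=\Phi(f_R)$ by~\eqref{fill}.

The difference $v=\tilde s-f_R$ satisfies, on all of $\R^m$,
\[
  \dv\bigl(\Theta(\nabla^2\tilde s)\nabla^3v\bigr)=
  \dv\bigl((\Theta(\nabla^2f_R)-\Theta(\nabla^2\tilde s))\nabla^3f_R\bigr).
\]
Here $|\nabla^2\tilde s|\le C\delta$ and
$\|\nabla^3f_R\|_{L^m}\le CR^{-1/2}$. Also $\nabla^3v\in L^{3m/4}$, and
$\nabla^2v\to0$ at infinity. The Calder\'on--Zygmund, H\"older and
Sobolev inequalities give
\[
  \|\nabla^3v\|_{L^{3m/4}}\le C\delta\|\nabla^3v\|_{L^{3m/4}}
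  +CR^{-1/2}\|\nabla^2v\|_{L^{3m}}\le\tfrac12\|\nabla^3v\|_{L^{3m/4}}.
\]
So $v$ is affine. It is constant, because $\nabla\tilde s$ and
$\nabla f_R$ vanish at the origin. Therefore the rescaled sheets
coincide with the ends of $\cN(\Pi,G)$ over $R\le|x|\le R'$. The part
of $\cN(\Pi,G)$ bounded by the spheres $|x|=2R$ has zero force,
and~(2) follows.
\end{proof}

\section{Frameworks}\label{frames}
Let $O\subset\C^m$ be a connected open set, and let
$\iota\colon M\looparrowright O$ be a Lagrangian immersion of a closed
connected manifold. We assume that $\iota$ is \emph{asymmetric}, which
means that $\cH\to\cH|_M$ is injective. This can be arranged by a
small perturbation near $D$ points.

A \emph{framework} is a finite set of bodies with a finite set of
\emph{joints}. An \emph{inner} joint is an admissible intersection
point of two bodies. An \emph{outer} joint is an admissible
intersection point of a body with a sheet of $M$. We require that
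different joints use different points on each body and on $M$, and
that a body has at most one outer joint.

Order the two sheets at each joint, putting $M$ first at outer joints.
A \emph{load} $q=(q_e)$ places the mass $q_e$ on the first sheet at
the joint $e$, and $-q_e$ on the second. Integration against these
masses on each body defines the \emph{balance map}
\[
  \cB\colon\{\text{loads}\}\longrightarrow\bigoplus\nolimits_B(\cH|_B)^*.
\]
A load is \emph{balanced} if $\cB q=0$. A \emph{motion} is a collection
of functions $h_B\in\cH|_B$ which agree at the inner joints. The
framework is \emph{rigid} if every motion is the restriction of a
single $h\in\cH$. The annihilator of the image of $\cB$ consists of
the motions which vanish at the outer joints.

\begin{lemma}\label{rigid}
Any finite set of bodies, each of which meets $O$, can be completed by
bodies in $O$ to a rigid framework without outer joints which has a
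balanced load with no zero entries. The joints can be chosen outside a
given finite set. These properties persist under small displacements
of the bodies.
\end{lemma}
\begin{proof}
Through every point of a Lagrangian sheet pass arbitrarily small
bodies meeting it admissibly there. Any two small bodies in $O$ are
connected by a path of bodies in $O$. So we can choose a compact
connected set $\mathcal S$ of bodies in $O$ such that each given body
meets some member admissibly. By compactness there is a finite set
$\mathcal S'$ of bodies in $O$ such that each member of $\mathcal S$
meets a member of $\mathcal S'$ admissibly, and conversely.

For a finite set $\mathcal C$ of bodies, call a body $B\subset O$
\emph{attached} if it has two disjoint determining sets consisting of
admissible intersections with members of $\mathcal C$. This is an open
condition. By compactness we can enlarge the given set, using bodies
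in $O$, to a finite set $\mathcal C$ such that all members of
$\mathcal S\cup\mathcal S'$ are attached, and each member of
$\mathcal C$ meets one of them admissibly.

A vector $(h_K)\in\bigoplus_{K\in\mathcal C}\cH|_K$ defines a function
$h_B\in\cH|_B$ on each attached body, by interpolation from a
determining set. Consider the following linear conditions on this
vector, for all attached $B,B'$ and all choices of determining sets:
\begin{itemize}
\item[(a)] $h_B(y)=h_K(y)$ at admissible points $y\in B\cap K$,
$K\in\mathcal C$;
\item[(b)] $h_B(y)=h_{B'}(y)$ at admissible points $y\in B\cap B'$.
\end{itemize}
We claim that every solution comes from a single $h\in\cH$.

By (a), $h_B$ does not depend on the determining set, and it depends
smoothly on $B$. Let $B\in\mathcal S$ and $B'\in\mathcal S'$ meet
admissibly at $y_0$. Define a smooth function near $y_0$ in $\C^m$ by
$h(y)=h_{B'+y-y_0}(y)$. By~(b), $h=h_{B_1}$ near $y_0$ on every body
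$B_1$ close to $B$. If $B_1$ passes through $y$ and has centre $y-v$,
then it contains the circle $y+(e^{it}-1)v$. On this circle every
element of $\cH$ is a combination of $1,\cos t,\sin t$. Applying
$\partial_t^3+\partial_t$ at $t=0$, we obtain
\[
  d^3h_y(iv,iv,iv)-3\,d^2h_y(iv,v)=0
\]
for an open set of vectors $v$. The two terms have different degrees,
so both vanish identically. Thus $h$ is a quadratic polynomial with
Hermitian leading part, that is, $h\in\cH$.

By analyticity, $h_{B_1}=h|_{B_1}$ for all $B_1$ near $B$, and by~(b)
the same holds near $B'$. These bodies sweep out an open set, so they
determine $h$. Hence $h$ is locally constant as a function of
$B\in\mathcal S$, and therefore constant. Applying~(a) to translates of
members of $\mathcal S\cup\mathcal S'$, we find that $h_K=h$ on an
open subset of each $K\in\mathcal C$. This proves the claim.

Finitely many of the conditions (a), (b) already have only these
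solutions. This remains true when the bodies $B,B'$ in them are
displaced slightly. Take two copies of this finite list, and use a
separate generic small translate for each occurrence of a body $B$ or
$B'$. Add these bodies to $\mathcal C$. As joints, take the two
determining sets on each new body and the points $y$ of the
conditions. By genericity the joints are distinct and miss the given
finite set.

This framework stays rigid when any one joint is removed. Indeed, one
copy of the list is then intact, and every new body keeps a
determining set. So each column of $\cB$ is a combination of the other
columns, and a generic balanced load has no zero entries. Finally,
under small displacements the space of motions cannot grow and always
contains the restrictions of $\cH$. Hence rigidity persists and the
rank of $\cB$ is constant, which gives the last statement.
\end{proof}

\begin{construction}[links]\label{links}
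Choose closed balls $U_1,\dots,U_D\subset M$ such that every tuple in
$U_1\times\dots\times U_D$ is determining. Put
$\Omega=M\times U_1\times\dots\times U_D$. For
$\omega=(x_0,\dots,x_D)\in\Omega$ there are unique numbers
$c_j(\omega)$ such that
\begin{equation}\label{dipole}
  \delta_{x_0}-\sum_{j=1}^Dc_j(\omega)\delta_{x_j}
\end{equation}
annihilates $\cH|_M$. As a function of $x_0$, each $c_j$ belongs to
$\cH|_M$.

Pass two bodies through each point $\iota(x_j)$, $0\le j\le D$,
meeting the sheet of $x_j$ admissibly. Complete them by
Lemma~\ref{rigid}, and add the $2D+2$ outer joints; for the moment we
allow these to coincide on $M$. We call the result a \emph{link}. By
rigidity its balance map is onto, and any masses at the outer joints
which annihilate $\cH$ extend to a balanced load. So there is a
balanced load $q^1$ which puts the masses~\eqref{dipole} on $M$. There
is also a balanced load $q^0$ with no zero entries which puts opposite
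masses at the two joints over each~$x_j$.

Translating the $2D+2$ bodies, we extend the link and its two loads
continuously to nearby $\omega$. We cover $\Omega$ by finitely many
such compact families. Given $C_0>0$, we multiply $q^0$ by a large
constant, so that all entries of $q^0+sq^1$ exceed $2$ in absolute
value for $|s|\le C_0\mathop{\mathrm{vol}}M$.
\end{construction}

A framework is a \emph{brace} if its balance map is onto and it has a
balanced load with no zero entries. This is an open condition. So a
link becomes a brace when its outer joints are slightly separated, and
a brace can be made to contain any given bodies which meet $O$. Every
body of a brace is connected to $M$ by a chain of joints, since
otherwise a locally constant motion would contradict the surjectivity
of~$\cB$.

For a point $x_e$ and a radius $d$, let $\beta_e$ denote a nonnegative
function of integral $1$, supported in the ball $B_d(x_e)$ and bounded
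by $Cd^{-m}$.

\begin{lemma}\label{sample}
Let $\Sigma_0\subset M$ be closed of measure zero. There is $c>0$ with
the following property. For large $n$ and $d=cn^{-1/m}$, there are
points $\omega^1,\dots,\omega^n\in\Omega$ and links with balanced loads
$q^0_k,q^1_k$, obtained from those at $\omega^k$ by changes tending to
zero as $n\to\infty$, such that:
\begin{itemize}
\item[(1)] the outer joints $x_e\in M$ are at distance more than $10d$
from each other and from $\Sigma_0$;
\item[(2)] the loads
$\bar q(g)=n^{-1}\bigl(q^0_k+g(x_0^k)\mathop{\mathrm{vol}}(M)\,q^1_k\bigr)$
satisfy
\[
  \nu_n:=d^{1-m/p}+\sup_g\Bigl\|\sum_{e\ \mathrm{outer}}
  \bar q_e(g)\beta_e-g\Bigr\|_{W^{-1,p}}\longrightarrow0,
\]
where $g$ ranges over the functions orthogonal to $\cH|_M$ with
$\|g\|_{C^1}\le C_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Take the points $\omega^k$ equidistributed for the product of the
normalised volumes. Cut $M$ into small cells. For large $n$, a cell of
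volume $v$ receives at most $Cnv$ outer joints, with $C$ independent
of the partition. If $c$ is small and $n$ is large, the cell contains
at least as many points which are more than $10d$ from each other,
from its boundary and from $\Sigma_0$. Move the outer joints to these
points by translating their bodies. Correct the loads using right
inverses of the balance maps, which are uniformly bounded. Let the
mesh of the partition tend to zero slowly. This gives~(1).

The sums in (2) are uniformly bounded. The contribution of the loads
$q^0_k$ tends weakly to zero. That of the loads $q^1_k$ tends weakly to
$g$, because $\int_Mg(x_0)c_j(\omega)\,dx_0=0$. The convergence is
uniform in $g$ by the Arzel\`a--Ascoli theorem. Since $L^\infty$ embeds
compactly in $W^{-1,p}$, we obtain~(2).
\end{proof}

\section{$H$-minimal immersions}\label{gluing}
We keep the assumptions on $\iota$ and $O$. Suppose that finitely many
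bodies are given, together with some transverse intersection points of
pairs of sheets of $M$ and the bodies. By \emph{gluing with accuracy
$\delta$} we mean the following operation. Replace $\iota$ by $\iota_u$
with $\|u\|_{C^2}\le\delta$, perturb each body in the same way, and
translate the bodies by $O(\delta)$. Then insert necks at the displaced
intersection points as in Lemma~\ref{insert}, removing discs of total
volume less than $\delta$.

\begin{theorem}\label{immersion}
For every small $\delta$, gluing $\iota$ to suitable bodies with
accuracy $\delta$ gives an $H$-minimal immersion of a closed connected
manifold in $O$ which has a simple point.
\end{theorem}

We also need a version for immersions which are already $H$-minimal. A
set of bodies is \emph{in general position} if they miss
$\iota(\Sigma)$, and all other multiple points of the union of
$\iota(M)$ and the bodies are resolvable double points. In the
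situation of Lemma~\ref{simple}, this is achieved by generic small
rigid motions.

\begin{proposition}\label{perturb}
Assume that $\iota$ is $H$-minimal and has a simple point. Let
$u_0\in C^\infty(M)$ and $\eta>0$. Then there are bodies in $O$ in
general position, and a neighbourhood $V$ of $\Sigma$, with the
following properties.
\begin{itemize}
\item[(1)] For every small $\delta$ and all sufficiently small $A>0$,
gluing with accuracy $\delta$ at some double points outside
$\overline V$ gives a connected $H$-minimal immersion with
$\|u-Au_0\|_{C^2(V)}\le\eta A$.
\item[(2)] Add any brace, and suppose that all multiple points of the
whole configuration are resolvable double points. Then, for every
small $\delta$, gluing with accuracy $\delta$ at all of them gives a
connected $H$-minimal embedding.
\end{itemize}
\end{proposition}

The proofs rest on a linear estimate which is uniform in the number of
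necks. Let $x_e$ be points of a closed Riemannian $m$-manifold at
mutual distances at least $6d$, where $d$ is small. Let
$0<\lambda_e\le\lambda<d$, and write $r_e=\dist(\cdot,x_e)$. Put
\[
  \sigma=m-\tfrac94,\qquad\mu=1+\sigma-\tfrac mp,\qquad
  \|Y\|_e=\lambda_e^{1-m/p}\bigl\|(1+r_e/\lambda_e)^\mu Y\bigr\|_{L^p}.
\]
Note that $\frac{m-2}2<\sigma<m-2$ and $\sigma\ge\frac34$. Define
\[
  \|Y\|_*=\inf\bigl(\|Y_0\|_{L^p}+\max_e\|Y_e\|_e\bigr),\qquad
  \tn v=\|v\|_{C^2}+\|\nabla^3v\|_*,
\]
where the infimum is over all decompositions $Y=Y_0+\sum Y_e$ with
$Y_e$ supported in $B_d(x_e)$. Clearly
$\|aY\|_*\le\|a\|_{L^\infty}\|Y\|_*$ and $\tn v\le C\|v\|_{W^{3,p}}$.

\begin{lemma}\label{linear}
Let $\cP$ be the sum of an elliptic differential operator of order
four and a smoothing operator, and assume that $\cP$ is invertible. If
\begin{equation}\label{sparse}
  (\lambda/d)^\sigma d^{-1}|\log d|\le1,
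\end{equation}
then $\tn{\cP^{-1}\dv Y}\le C\|Y\|_*$, with $C$ independent of $d$, of
the points $x_e$ and of the scales $\lambda_e$.
\end{lemma}
\begin{proof}
The term $Y_0$ is covered by the $L^p$ theory. Assume that
$\|Y_e\|_e\le1$ for all $e$, and put $\kappa=(\lambda/d)^\sigma d^{-1}$.
Since $0<\mu<m/p'$, H\"older's inequality gives
$\|Y_e\|_{L^1}\le C\kappa d^m$.

The operator $\mathcal T=\nabla^3\cP^{-1}\dv$ is bounded on $L^p$, and
its kernel is $O(\dist^{-m})$. By Stein's theorem~\cite{St} it is also
bounded for the norm $\|r_e^\mu Y\|_{L^p}$. Hence
$\|\mathcal TY_e\|_e\le C$. Split $\mathcal TY_e$ into three parts. The
part in $r_e<d$ is the new term with index $e$. The part in
$d\le r_e<2d$ has $L^p$-norm at most $C\kappa d^{m/p}$. There are at
most $Cd^{-m}$ such parts and they are disjoint, so their sum has
$L^p$-norm at most $C\kappa$. The part in $r_e\ge2d$ is bounded by
$C\kappa d^mr_e^{-m}$, and the sum of these parts is at most
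$C\kappa|\log d|$ everywhere. So $\|\mathcal T\sum Y_e\|_*\le C$.

For $k\le2$, the kernel of $\nabla^k\cP^{-1}\dv$ is $O(\dist^{1-m})$.
At a given point, at most one $e$ has $r_e<2d$. Its contribution is at
most $C$ by H\"older's inequality, because $p>m$ and $\sigma>0$. The
other terms contribute at most $C\kappa\sum d^mr_e^{1-m}\le C\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{immersion} and
Proposition~\ref{perturb}]
We call the theorem case~I and the proposition case~II. In case~I put
$A=1$ and $u_0=0$. In case~II we have $\rho=0$. Use
Construction~\ref{links} with $C_0=\|\rho+\cJ u_0\|_{C^1}+1$.

\smallskip\emph{Step 1: the data.}
In case~I, the set $\iota(M)$ and all the links lie in the interior of
a compact subset of $O$. Fix a brace in $O$ having a point which is
outside this compact set and lies on only one body. Let $\Sigma_0$ be
its set of outer joints. In case~II put $\Sigma_0=\Sigma$. Take the $n$
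links of Lemma~\ref{sample}, in general position in case~II.

Necks will be inserted at the joints of the links and of the brace, if
there is one. In Proposition~\ref{perturb}\,(2) they will also be
inserted at the remaining double points, which we call \emph{extra}.
Put $t=A/n$ for each link, and $t=\delta A/n$ for the brace. For each
of these frameworks fix a right inverse $\cB^{-1}$ of its balance map;
for the links these can be taken uniformly bounded. Let $q^b$ be a
balanced load on the brace with no zero entries.

On a body $B$, let $\cP_B$ be the sum of $\cJ$ and the orthogonal
projection onto $\cH|_B$. It is invertible by Lemma~\ref{body}. On $M$
we use
\[
  \cP=\cJ+T,\qquad T=\Lambda e^{\tau\Delta}.
\]
The norm of $(\cJ+\Lambda)^{-1}\colon L^p\to W^{3,p}$ tends to zero as
$\Lambda\to\infty$. Also $e^{\tau\Delta}$ tends to the inclusion
$W^{3,p}\to L^p$ in norm as $\tau\to0$. So we can choose $T$ such that
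$\cP$ is invertible and $\|\cP^{-1}\|_{L^p\to W^{3,p}}$ is as small as
we wish. Let $\pi$ be the orthogonal projection onto $(\cH|_M)^\perp$.
As $T$ is smoothing, there is $\delta_1\in(0,1)$ such that
$\|w\|_{W^{3,p'}}\le\delta_1$ implies
$\|\pi Tw\|_{C^1}+\|(1-\pi)Tw\|_{C^0}\le1$.

The parameters are chosen in the following order:
\begin{itemize}
\item[I:] the brace, $T$, $\delta_1$, $\delta$, $R$, $R'$, and finally
$n\to\infty$;
\item[II:] $T$, $\delta_1$, $n$ and the links, the brace, $\delta$,
$R$, $R'$, and finally $A\to0$.
\end{itemize}
The symbol $o(1)$ refers to the final limit. Constants $C$ depend at
most on the choices up to $\delta_1$. Constants $C'$ may depend on all
choices made before $\delta$.

\smallskip\emph{Step 2: the map.}
Let $\mathcal X$ be the closed convex set of tuples $(u,(u_B),r)$ of
the following kind. The functions $u$ on $M$ and $u_B$ on the bodies
belong to $W^{3,p}$ and have $C^2$-norms at most $\delta$. The function
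$w=u-Au_0$ satisfies $\|w\|_{W^{3,p'}}\le\delta_1A$. On each framework,
$r$ is a load in the image of $\cB^{-1}$ with $|r|\le C_1\delta t$,
where $C_1$ is fixed in Step~3.

Such a tuple defines the immersion $\iota_u$ and perturbed bodies
$X_B$. We translate each perturbed body which has an outer joint $e$,
so that its point belonging to this joint coincides with
$\iota_u(x_e)$. Thus the outer joints do not move on $M$. All other
intersection points at which we glue move by at most $C'\delta$.

The function
\[
  g=\rho+A\cJ u_0-\pi Tw
\]
is orthogonal to $\cH|_M$, and $\|g\|_{C^1}\le C_0A$. Put the load
$q=A\bar q(g/A)+r$ on the links and $q=tq^b+r$ on the brace. Each entry
has a fixed sign and is bounded away from zero on $\mathcal X$. Since
joints are admissible, we can apply Construction~\ref{nforce} at each
joint with the flux $|q_e|$, taking for $S^+$ the sheet which carries
the positive mass. At an extra point we apply it with the flux
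$\delta^2A/n$, in a good order. In all cases $\Pi_0$ is the unperturbed
pair of tangent planes.

Let $F$ be the sum of all the neck forces, and let $\lambda_e$ be their
scales. Let $M_\lambda\subset M$ be the union of the balls of radii
$10\lambda_e$ around the gluing points. Define $u'=Au_0+w'$ and $u_B'$
by the linear equations
\begin{align}
  \cP w'+\dv(a(u)\cD u')&=F-g+\mathbf 1_{M_\lambda}(1-\pi)Tw
  &&\text{on }M,\label{eqM}\\
  \cP_Bu_B'+\dv(a(u_B)\cD u_B')&=F&&\text{on }B.\label{eqB}
\end{align}
They are uniquely solvable in $W^{3,p}$ for small $\delta$. For each
body fix a subspace $\cH_B\subset\cH$ which restricts isomorphically
onto $\cH|_B$, by transporting one such subspace for $N$. Let
$\mathbf c\in\bigoplus(\cH|_B)^*$ consist of the functionals
$h\mapsto\int_B(h\circ X_B)F$, $h\in\cH_B$. Put
$r'=r-\cB^{-1}\mathbf c$.

\smallskip\emph{Step 3: the map preserves $\mathcal X$.}
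By Lemma~\ref{insert}\,(1), each neck force has total mass
$\hat q_e=\pm q_e(1+O(\delta))$, its $L^1$-norm is at most $C(R)|q_e|$,
and its support has diameter $o(1)$. The load $q-r$ is balanced. Hence
$\mathbf c=\cB r+O(\delta t)+o(t)$ on each framework, the extra points
being included in the error. As $\cB^{-1}\cB r=r$, we get
$|r'|\le C_1\delta t$ for a suitable $C_1$. In case~I this constant
depends only on the families of links and the brace, and not on~$T$.

Functions in $W^{1,p}$ are H\"older continuous with exponent $1-m/p$.
Testing against them and using Lemma~\ref{sample}\,(2), we see that the
right side of~\eqref{eqM} has $W^{-1,p'}$-norm at most
$(C\nu_n+C'\delta+o(1))A$. So
\[
  \|w'\|_{W^{3,p'}}\le(C\nu_n+C'\delta+o(1))A+C\delta\|w'\|_{W^{3,p'}}.
\]
With either order of choices this gives
$\|w'\|_{W^{3,p'}}\le\delta_1A$.

It remains to prove that
\begin{equation}\label{small}
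  \tn{u'}\le\delta,\qquad\tn{u_B'}\le\delta,
\end{equation}
for the norms defined by the displaced gluing points and the scales
$\lambda_e$. On $M$ in case~I we use the radius $d=cn^{-1/m}$. Then
$\lambda\le CRd^{m/(m-2)}$, and~\eqref{sparse} holds for large $n$
because $2\sigma>m-2$. In all other situations the gluing points are
separated by a distance which does not change in the final limit. We
then use a fixed radius $d$, and~\eqref{sparse} holds since
$\lambda\to0$.

Bogovski\u\i's solution of the divergence equation in a
ball~\cite[\S III.3]{Ga} has a kernel of size $O(\dist^{1-m})$. With
Lemma~\ref{insert}\,(1), it represents each neck force as
\[
  \dv Y_e+\hat q_e\beta_e,\qquad
  |Y_e|\le CR^{-1/2}\lambda_e^{-1}(1+r_e/\lambda_e)^{1-m},
\]
with $Y_e$ supported in $B_d(x_e)$; in case~II read $C'$ for $C$. Since
$\sigma<m-2$, we have $\|\sum Y_e\|_*\le C'R^{-1/2}$.

When $d$ is fixed, all other terms on the right of \eqref{eqM}
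or~\eqref{eqB} are $o(1)$ in $L^\infty$. Lemma~\ref{linear} then gives
\[
  \tn{u'}\le C'\bigl(\delta\tn{u'}+R^{-1/2}\bigr)+o(1),
\]
and likewise for $u_B'$. This implies~\eqref{small}.

On $M$ in case~I, the function $\sum(\hat q_e-\bar q_e(g))\beta_e$,
summed over the outer joints of the links, is bounded by a multiple of
$\delta$ which does not depend on $T$. The function
$\sum\bar q_e(g)\beta_e-g$ is $o(1)$ in $W^{-1,p}$ by
Lemma~\ref{sample}. The terms $\hat q_e\beta_e$ of the brace and the
last term of~\eqref{eqM} are $o(1)$ in $L^p$. So
\[
  \tn{u'}\le C_2\delta\,\|\cP^{-1}\|_{L^p\to W^{3,p}}
  +C\bigl(\delta\tn{u'}+R^{-1/2}\bigr)+o(1),
\]
with $C_2$ independent of $T$. We choose $T$ so that the first term is
at most $\delta/4$. Then~\eqref{small} follows again.

\smallskip\emph{Step 4: the fixed point.}
Fix all the parameters. The right sides of \eqref{eqM}
and~\eqref{eqB} are bounded in $L^\infty$ on $\mathcal X$, and they
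depend continuously on the tuple in $L^p$. So our map is continuous,
and it preserves the intersection of $\mathcal X$ with a large ball. On
this set the coefficients $a(u)$, $a(u_B)$ are bounded in $C^{1-m/p}$.
By Schauder estimates the image is bounded in $C^{3,1-m/p}$, and hence
relatively compact. Schauder's theorem gives a fixed point.

At the fixed point $\mathbf c=0$. By \eqref{expand} and~\eqref{eqB},
$\Phi(X_B)=F-h|_B$ for some $h\in\cH_B$. Then~\eqref{noether} gives
$\int_Bh\cdot(h\circ X_B)=0$. Since $X_B$ is close to the inclusion,
$h=0$. On $M$, equations \eqref{expand} and~\eqref{eqM} give
\[
  \Phi(\iota_u)=F-\mathbf 1_{M\setminus M_\lambda}\,h_0\circ\iota,
  \qquad\text{where }h_0\in\cH,\quad h_0\circ\iota=(1-\pi)Tw.
\]
The second fundamental forms of the sheets are bounded by
$C'(1+|\nabla^3u|)$ and $C'(1+|\nabla^3u_B|)$. By~\eqref{small}, the
left side of~\eqref{curv} is at most $C'(R/R')^\sigma+o(1)$. So
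Lemma~\ref{insert}\,(2) applies at every gluing point.

We obtain a closed connected Lagrangian immersion whose only force is
$-\mathbf 1_{M\setminus M_\lambda}h_0\circ\iota$.
Applying~\eqref{noether} to it, we find
\[
  \int_{M\setminus M_\lambda}(h_0\circ\iota)(h_0\circ\iota_u)=0.
\]
The immersion $\iota$ is asymmetric, $\iota_u$ is close to it, and
$M_\lambda$ has volume $o(1)$. Hence $h_0=0$, and the glued immersion
is $H$-minimal.

In case~I the chosen point of the brace is simple, which proves
Theorem~\ref{immersion}. In Proposition~\ref{perturb}\,(2), the double
points of the perturbed configuration are exactly the displaced double
points of the original one, because $\delta$ is chosen after the
configuration. All of them are replaced by embedded necks, so the
result is embedded.

\smallskip\emph{Step 5: the estimate in
Proposition~\ref{perturb}\,{\rm(1)}.}
Let $V$ be the $d$-neighbourhood of $\Sigma$, where $d=cn^{-1/m}$. Take
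any sequence $A\to0$. After passing to a subsequence, $w/A$ converges
weakly in $W^{3,p'}$ to some $v$, and $g/A$ and $\hat q_e/A$ converge
to some $g^*$ and $q_e^*$. Away from the joints we have
$\cJ u+\dv(a(u)\cD u)=0$ with $|a(u)|\le C\delta$. Interior estimates
show that $u=O(A)$ in $W^{3,p}_{\mathrm{loc}}$ there, and so $w/A\to v$
in $C^2(V)$. They also show that the bounded coefficient $a(u)$ tends
to zero almost everywhere. Passing to the limit in~\eqref{eqM}, we get
\[
  \cP v=\Bigl(\sum q_e^*\beta_e-g^*\Bigr)+\sum q_e^*(\delta_{x_e}-\beta_e).
\]
The first term contributes at most $C\nu_n+C'\delta$ to the $C^2$-norm
of $v$. The derivatives of order at most three of the kernel of
$\cP^{-1}$ are $O(\dist^{1-m})$. So on $V$ the second term contributes
at most $C\sum d^{m+1}r_e^{1-m}\le Cd$. The total is less than $\eta$
if $n$ is large and $\delta$ is small.
\end{proof}

\section{$H$-minimal embeddings}\label{embed}
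Theorem~\ref{immersion} gives no control of the self-intersections. We
shall make them generic by means of Proposition~\ref{perturb}\,(1).
This prescribes a deformation only up to a small relative error, so we
need a quantitative form of transversality. We use two standard facts
about the members of a bounded subanalytic family, see~\cite{YC}. Those
of dimension at most one have uniformly bounded length. Those of
positive codimension have $c$-neighbourhoods of volume at most $Cc$.

\begin{lemma}\label{sard}\

{\rm(1)} Let $Z_0\subset\R^l$ be closed, nowhere dense and subanalytic.
There are $\tau\in\R^l$, $c>0$ and a sequence of positive numbers
$A\to0$ such that $\dist(A\tau,Z_0)\ge cA$.

{\rm(2)} Let $f$ be an analytic map from an analytic Riemannian
$l$-manifold to $\R^l$, and let $K$ be a compact subanalytic subset of
the manifold. There are $\tau\in\R^l$, $c>0$ and a sequence of positive
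numbers $A\to0$ with the following property: if $x\in K$ and
$|f(x)+A\tau|\le cA$, then $|df_x(v)|\ge cA|v|$ for all~$v$.
\end{lemma}
\begin{proof}
The sets $A^{-1}Z_0\cap[-2,2]^l$ form a bounded subanalytic family. For
small $c$ their $2c$-neighbourhoods do not cover $[-1,1]^l$. Choose an
uncovered point for each $A$, and pass to a convergent sequence. This
proves~(1).

For (2), let $Z(A,c)$ be the set of $\tau\in[-2,2]^l$ such that
$-A\tau=f(x)$ for some $x\in K$ where the least singular value of
$df_x$ is less than $cA$. If $x$ is a regular point, then
$|df_x^{-1}e_j|\ge(\sqrt l\,cA)^{-1}$ for some coordinate vector $e_j$.
The regular points of $K$ over a line parallel to $e_j$ form a curve of
uniformly bounded length. So the part of this curve where the
inequality holds has an image of length at most $CcA$. By the theorems
of Fubini and Sard, $Z(A,c)$ has volume at most $Cc$. The boundaries of
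these sets form a bounded subanalytic family of positive codimension.
Hence the $2c$-neighbourhood of $Z(A,c)$ also has volume at most $Cc$,
and we conclude as in~(1).
\end{proof}

For an immersion $\iota$ of a closed $m$-manifold in $\C^m$, let
$I(\iota)\in\Z/2$ be the number of double points of a generic smooth
perturbation. It is invariant under regular homotopy.

\begin{theorem}\label{main}
Let $m\ge3$, and let $\iota\colon M\looparrowright\C^m$ be a Lagrangian
immersion of a closed connected manifold. Let $O$ be a neighbourhood of
$\iota(M)$, and let $\eta>0$. Then for every sufficiently large
$k\equiv I(\iota)\pmod2$ there is an $H$-minimal Lagrangian embedding
\[
  M\cs k\cK^m\hookrightarrow O
\]
which is $\eta$-close to $\iota$ in the $C^1$-norm outside a subset of
$M$ of volume less than~$\eta$.
\end{theorem}
\begin{proof}
We may assume that $O$ is open and connected and that $\iota$ is
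asymmetric. We perform finitely many gluings, each with an accuracy as
good as we please. So the statement on approximation will hold, and
all the immersions will be asymmetric and lie in $O$.
Theorem~\ref{immersion} gives an $H$-minimal immersion
$j\colon L\looparrowright O$ with a simple point. We keep the notation
$j$, $L$ after each modification. Proposition~\ref{perturb}\,(1)
preserves the existence of a simple point. Every multiple point of its
result is either a resolvable double point or comes from a pair close
to~$\mathcal W$.

\smallskip\emph{Step 1: transversality.}
Cover the compact set of nontransverse pairs in $\mathcal W$ by
finitely many open sets $V_i\times V_i'$ with
$\overline V_i\cap\overline V{}_i'=\varnothing$. Apply
Lemma~\ref{sard}\,(2) to $f(x,y)=j(x)-j(y)$ on $L\times L$. Let $u_0$
be the Hamiltonian of the translation by $\tau$ near $\overline V_1$,
and zero near $\overline V{}_1'$. Apply
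Proposition~\ref{perturb}\,(1) with an error $\eta_1\ll c$ and with $A$
from the sequence of the lemma.

After a reparametrisation close to the identity, $f$ is replaced by
$f+A\tau+O(\eta_1A)$, in the $C^1$-norm near
$\mathcal W\cap(\overline V_1\times\overline V{}_1')$. By the lemma,
all zeros of the new map there are transverse. For small $A$, the
remaining nontransverse pairs are close to the old ones. So they are
covered by the other sets $V_i\times V_i'$, intersected with
$V\times V$. By induction on the number of sets, we make all pairs
transverse.

\smallskip\emph{Step 2: general position.}
Now $\Sigma$ is finite. Given a small tuple
$\tau=(h_x)\in\cH^\Sigma$, move a small disc around each $x\in\Sigma$
by the time-one flow of $h_x$. Consider the tuples for which the discs
have a triple point or a nonresolvable intersection. By
Proposition~\ref{angles} and a dimension count, near the origin they
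lie in a closed nowhere dense subanalytic set $Z_0$. Take $\tau$, $c$
and $A$ from Lemma~\ref{sard}\,(1), and apply
Proposition~\ref{perturb}\,(1) with $\eta_1\ll c$ and $u_0=h_x\circ j$
near each~$x$.

If the new discs had a triple point or a nonresolvable intersection,
then rigid motions of size $O(\eta_1A)$ would produce the same defect
for the discs moved by $A\tau$. This contradicts
$\dist(A\tau,Z_0)\ge cA$. So all multiple points of $j$ are now
resolvable double points.

\smallskip\emph{Step 3: resolution.}
Take a small body $B\subset O\setminus j(L)$. Choose much smaller
bodies, transverse to $B$, whose admissible intersections with $B$
include two disjoint determining sets. They meet $B$ in $a$ points
altogether, and $a$ is even, because mod~$2$ intersection numbers in
$\C^m$ vanish. Make a disjoint translated copy of this configuration in
$O\setminus j(L)$, with $\widetilde B$ in place of $B$. By
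Lemma~\ref{body}\,(2), add one more small body which meets
$\widetilde B$ in exactly two points.

The set $O'=O\setminus(B\cup\widetilde B)$ is connected. Take the
bodies of Proposition~\ref{perturb} in $O'$. Complete the much smaller
bodies to a brace, using bodies in $O'$. By small rigid motions put
everything in general position, including $B$ and $\widetilde B$. Then
remove $B$ and $\widetilde B$, and let $k_1$ be the number of double
points of the remaining configuration, including those of~$j$.

Now add to the brace $l_1$ concentric copies of $B$ and $l_2$
concentric copies of $\widetilde B$, with distinct radii close to the
original one. These copies are pairwise disjoint. Give each of them its
two determining sets as joints. The balance map is still onto, and any
masses on one of the two sets extend to a balanced load. So we again
have a brace. The configuration has
\[
  k_1+l_1a+l_2(a+2)
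\]
double points, and Proposition~\ref{perturb}\,(2) resolves all of them.
Since $\gcd(a,a+2)=2$, this number takes every large value of the
parity of $k_1$.

\smallskip\emph{Step 4: the topological type.}
Let $k$ be the total number of necks used in all the steps. We have
seen that it takes every large value of one parity. Adding a body does
not change the invariant $I$. Up to regular homotopy, a neck can be
shrunk until it misses all other sheets of a generic perturbation, so
inserting it changes $I$ by one. As we end with an embedding,
$k\equiv I(\iota)\pmod2$.

Suppose that $l$ bodies were used. Then $l$ of the necks form the
connected sum of $M$ with these bodies, and each of the other $k-l$
necks adds a $1$-handle. So the embedded manifold is the connected sum
of $M$ with $k$ manifolds, each of which is $S^{m-1}\times S^1$ or
$\cK^m$. For odd $m$ it is nonorientable, since the bodies are. For
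even $m$ its Euler characteristic is $\chi(M)-2k$, whereas a closed
orientable Lagrangian submanifold of $\C^m$ has Euler characteristic
zero. So it is nonorientable for large $k$ in this case too. Finally,
$X\cs(S^{m-1}\times S^1)\cong X\cs\cK^m$ for every nonorientable $X$.
Hence the manifold is $M\cs k\cK^m$.
\end{proof}

\section{Topology of $H$-minimal Lagrangian submanifolds}
We can now compare the $H$-minimal embedding problem with the
Lagrangian one.

\begin{theorem}\label{stable}
For every closed connected manifold $M$ of dimension $m\ge3$ there is
$k_0$ such that the following conditions are equivalent for
$k\ge k_0$:
\begin{itemize}
\item[(1)] $M\cs k\cK^m$ has a Lagrangian embedding in $\C^m$;
\item[(2)] $M\cs k\cK^m$ has an $H$-minimal Lagrangian embedding in
$\C^m$.
\end{itemize}
If $TM\otimes\C$ is trivial, they hold for all large $k$ of at least
one parity.
\end{theorem}
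\begin{proof}
For each parity for which (1) holds for some $k$, fix one such
embedding. Its invariant $I$ vanishes, so Theorem~\ref{main} gives~(2)
for all large $k$ of this parity. The last statement follows from the
Gromov--Lees theorem and Theorem~\ref{main}.
\end{proof}

\begin{remark}
Handles cannot be omitted from Theorem~\ref{main}, even when $\iota$ is
an embedding. A closed $H$-minimal Lagrangian in $\C^m$ has nonzero
Maslov class, since otherwise $\theta$ would be constant and the
submanifold would be minimal. There is, however, a Lagrangian embedding
of $S^2\times S^1$ in $\C^3$ with zero Maslov class~\cite{EEMS}.
\end{remark}

\begin{example}[three-manifolds]\label{dim3}
Let $M$ be a closed connected orientable $3$-manifold. By~\cite{EEMS},
$M\cs(S^2\times S^1)$ has a Lagrangian embedding in $\C^3$, and hence
so does $M\cs2(S^2\times S^1)$. Applying Theorem~\ref{main} to both, we
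see that $M\cs k\cK^3$ is an $H$-minimal Lagrangian submanifold of
$\C^3$ for \emph{all} large~$k$.

These manifolds are not prime, so they do not fibre over the circle. If
$M$ is hyperbolic, they have positive simplicial volume, so they admit
no nontrivial circle action~\cite{Gr}. Thus neither of the two
fibrations found in~\cite{MP} is a consequence of $H$-minimality.
\end{example}

\begin{example}[fundamental groups]\label{groups}
Let $G$ be a finitely presented group, and let $m\ge4$. Embed a finite
$2$-complex with fundamental group $G$ in $\R^{m+1}$, and let $M$ be
the boundary of its regular neighbourhood. Then $\pi_1(M)=G$, and $M$
is stably parallelisable, so $TM\otimes\C$ is trivial. Therefore the
free product of $G$ with a free group of suitable rank is the
fundamental group of a closed $H$-minimal Lagrangian submanifold
in~$\C^m$.
\end{example}

\begin{example}[limit sets]
Let $K\subset\C^m$ be nonempty, compact and connected, and let $O$ be
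its $\eta$-neighbourhood. A Hamiltonian isotopy supported in $O$ moves
a small body so that it passes through any given finite subset of $O$.
Applying Theorem~\ref{main} to the result, we see that $K$ is a
Hausdorff limit of closed connected embedded $H$-minimal Lagrangian
submanifolds, each of which is a connected sum of Klein bottles.
\end{example}

\end{document}
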